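\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qlb}{\overline{\Q}_\ell}
\newcommand{\Mo}{\mathcal{M}}
\newcommand{\Hdg}{\chi_{\operatorname{Hdg}}}
\newcommand{\MHM}{\operatorname{MHM}}
\newcommand{\MHS}{\operatorname{MHS}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Mot}{\operatorname{Mot}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Fr}{\operatorname{Fr}}
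\newcommand{\Gal}{\operatorname{Gal}}

\begin{document}

\title{A Class Number Obstruction to Motivic Intersection Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the class of the intersection Hodge module of a complex projective variety $X$ need not be a linear combination of classes of varieties over $X$, even if arbitrary mixed Hodge structures are admitted as coefficients.
This settles a problem that arose in comparing the Goresky-MacPherson $L$-class with the intersection Hirzebruch class.
The counterexamples have dimension four, which is minimal, and the obstruction is a residue modulo the class number of $\Q(\sqrt{-p})$.
An arithmetic form of the obstruction shows that the map from the Grothendieck ring of varieties to that of motives is not surjective over any finitely generated field of characteristic zero.
In particular, there is an abelian variety over $\Q$ whose $L$-function is not a quotient of Hasse-Weil zeta functions.
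\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We prove that the intersection complex of a singular algebraic variety cannot in general be obtained by adding and subtracting varieties.
The obstruction comes from the class number of an imaginary quadratic field.
Its arithmetic counterpart shows that not every motive over $\Q$ is a virtual variety.

The question originates in the theory of characteristic classes.
Brasselet, Sch\"urmann and Yokura \cite{bsy} proposed that the Goresky-MacPherson class $L_*(X)$ of a compact pure-dimensional complex variety equals the Hodge-theoretic class $IT_{1*}(X)$.
Banagl and Wrazidlo \cite{bw} approached this by an axiomatic uniqueness theorem in ambient Grassmannians, from which they and Sch\"urmann \cite{bsw} derived the equality for Schubert varieties in Grassmannians.
A second approach needs no ambient space and uses the homomorphism
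\[
\Hdg\colon K_0(\Var/X)\longrightarrow K_0(\MHM(X)),\qquad [f\colon Y\to X]\longmapsto [f_!\Q^H_Y],
\]
from varieties over $X$ to mixed Hodge modules.
Its target is a module over the Grothendieck ring $K_0(\MHS)$ of graded-polarizable rational mixed Hodge structures.
Let $\Mo(X)$ be the submodule generated by the image of $\Hdg$.
We call its elements \emph{motivic}.
Let $[IC_X]$ be the class of the intersection Hodge module, shifted so that it restricts to $\Q^H$ on the smooth locus.

Building on work of Fern\'andez de Bobadilla, Pallar\'es and Saito \cite{fps}, Aligholi, Maxim and Sch\"urmann \cite{ams} showed that $L_*(X)=IT_{1*}(X)$ whenever $[IC_X]$ is motivic.
This criterion covers rational homology manifolds, isolated singularities, and toric, Schubert and Richardson varieties.
In \cite[Section 1]{ams} they record, as a very difficult open problem, the question whether $[IC_X]$ always lies in the image of $\Hdg$, or at least in $\Mo(X)$; see also \cite[Section 10]{fps2}.
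Our main result answers both forms of the question in the negative.
Throughout, $p>3$ is a prime with $p\equiv 3 \bmod 4$, and $h=h(-p)$ is the class number of $\Q(\sqrt{-p})$.

\begin{thm}[Obstruction Theorem]\label{thm main}
There is a normal complex projective fourfold $X$, with singular locus $\PP^1$, such that $N\cdot[IC_X]\in\Mo(X)$ can hold for an integer $N$ only if $h$ divides $N$.
\end{thm}

Since $h(-23)=3$ and $h(-p)\to\infty$, this leads to a sharp answer.

\begin{cor}\label{cor sharp}
The class $[IC_X]$ is motivic for all complex varieties $X$ of pure dimension $n$ if and only if $n\leq 3$.
For $n\geq 4$, there is no integer $N>0$ such that $N\cdot[IC_X]$ is motivic for all projective $X$ of dimension $n$.
\end{cor}

Behind the theorem lies the fact that a single cohomology group of a family of varieties need not be motivic.
This leads to an older question.
In his letter to Serre of 16 August 1964 \cite{gs}, Grothendieck introduced the ring $K_0(\Var_K)$ and its homomorphism to the Grothendieck ring of motives over a field $K$, and asked how far this map is from being bijective.
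In characteristic zero, Gillet and Soul\'e \cite{gillet} constructed the homomorphism with values in Chow motives.
We write $\Mot_K$ for Chow motives with rational coefficients.

Fix a prime $\ell$.
Let $R_\ell(K)$ be the Grothendieck ring of continuous finite-dimensional $\Q_\ell$-representations of the absolute Galois group $G_K$.
Let $\Mo_\ell(K)$ be the subring generated by $[\Q_\ell(1)]$ and the classes
\[
[Y]_\ell=\sum_i(-1)^i[H^i_c(Y_{\overline K},\Q_\ell)]
\]
of all $K$-varieties $Y$.

\begin{thm}\label{thm arithmetic}
Let $K$ be a finitely generated field of characteristic zero.
There is an abelian variety $B$ over $\Q$ such that $N\cdot[H^1(B_{\overline K},\Q_\ell)]\in\Mo_\ell(K)$ can hold only if $h$ divides $N$.
\end{thm}

\begin{cor}\label{cor arithmetic}
Let $K$ be a finitely generated field of characteristic zero.
\begin{enumerate}
\item[(a)] The homomorphism $K_0(\Var_K)[\LL^{-1}]\to K_0(\Mot_K)$ is not surjective.
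\item[(b)] There is a projective threefold over $K$, with one singular point, whose $\ell$-adic intersection cohomology has Euler class outside $\Mo_\ell(K)$.
\item[(c)] There is an abelian variety $B$ over $\Q$ such that $L(B,s)$ is not a finite product of factors $\zeta(Y_i,s-a_i)^{\pm1}$, with $Y_i$ of finite type over $\Z$ and $a_i\in\Z$, even up to finitely many Euler factors.
\end{enumerate}
\end{cor}

Both theorems rest on one congruence.
Let $g$ be an automorphism of order $p$ of a variety.
Sum the Hodge levels in each eigenspace of $g$ on cohomology, and weight the results with the Legendre symbol.
The resulting integer is always divisible by $h$ (Theorem~\ref{thm hodge congruence}).
For the single group $H^1$ of a suitable abelian variety, it equals $1$.
Nearby cycles transfer the congruence from automorphisms to local monodromy, and a family of cones makes $H^1$ visible in the intersection complex.
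In the arithmetic case, Frobenius slopes replace Hodge levels, and inertia replaces monodromy.

The computations behind the congruence have a long history.
Class numbers appear in the multiplicities of group actions on holomorphic differentials in the work of Hecke \cite{hecke}, and in equivariant signatures in that of Ewing \cite{ewing}.
The derivative of the holomorphic Lefschetz formula used in Section~\ref{sec hodge} is familiar from the work of Maillot and R\"ossler \cite{mr} on the Gross-Deligne conjecture.
Determinants of $\ell$-adic cohomology were expressed through Gauss and Jacobi sums by T.~Saito \cite{tsaito} and Loeser \cite{loeser}, and Section~\ref{sec finite} follows that circle of ideas.
Our contribution is to turn such formulas into an obstruction that vanishes on all varieties, and to show that intersection complexes violate it.
We know of no earlier example of either of the failures established here.

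The obstruction is torsion, and this limits its reach.
We do not decide whether each individual $[IC_X]$ has a nonzero motivic multiple, nor whether the map in Corollary~\ref{cor arithmetic}(a) is surjective for $K=\C$.
Our fourfolds do satisfy $L_*=IT_{1*}$, by the result of \cite{ams} on one-dimensional singular loci.

\medskip
\textbf{Notation.}
Varieties are reduced, separated and of finite type, and may be reducible.
We write $\LL$ for the class of $\Aff^1$ and of its realizations $\Q(-1)$ and $\Q_\ell(-1)$.
The Legendre symbol modulo $p$ is denoted by $\kappa$, with $\kappa(0)=0$.
The fractional part of $x$ is $\{x\}\in[0,1)$, and $e(F)$ is the Euler characteristic of $F$.

\section{Preliminaries}\label{sec prelim}

This section collects the formal properties of motivic classes and the arithmetic input.

\subsection{Motivic Classes}
For a morphism $f$ of complex varieties, the operations $f^*$ and $f_!$ on $K_0(\MHM(-))$ are $K_0(\MHS)$-linear and commute with $\Hdg$; see \cite[Section 4]{schuermann}.
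Hence they preserve motivic classes.
Every class supported on a finite set is motivic.

\begin{prop}\label{prop threefold}
If $X$ has pure dimension at most $3$, then $[IC_X]\in\Mo(X)$.
\end{prop}

\begin{proof}
The normalization map pushes the intersection complex forward to the intersection complex, so we may assume that $X$ is normal.
By the remarks above, we may remove finitely many points from $X$.
This settles dimensions at most $2$.

In dimension $3$, choose a projective resolution $\pi\colon\widetilde X\to X$ that is an isomorphism over the smooth locus.
After removing finitely many points, the singular locus is a smooth curve $C$ or empty, and all fibers have dimension at most one.
We may also assume that the one-dimensional components of the fibers are parametrized by a finite \'etale cover $C'\to C$.
Then $\pi$ is semismall, and the decomposition theorem gives
\[
\pi_*\Q^H_{\widetilde X}\cong IC_X\oplus R^2\pi_*\Q^H_{\widetilde X}[-2].
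\]
The fundamental classes of the components identify $R^2\pi_*\Q^H_{\widetilde X}$ with the direct image of $\Q^H_{C'}(-1)$.
Thus $[IC_X]=\Hdg([\widetilde X]-[C'\times\Aff^1])$.
\end{proof}

\subsection{The Class Number}
Since $p\equiv3\bmod4$, the character $\kappa$ is odd.
Since $p>3$, Dirichlet's class number formula reads $h=-\frac1p\sum_{j=1}^{p-1}j\kappa(j)$.
A change of summation variable gives
\begin{equation}\label{eq dirichlet}
\sum_{j\bmod p}\kappa(j)\Bigl\{\frac{bj}{p}\Bigr\}=-\kappa(b)\,h\qquad\text{for all } b\in\Z.
\end{equation}
Both sides vanish when $p$ divides $b$.

\subsection{An Abelian Variety with Complex Multiplication}\label{sec cm}
Each of the $(p-1)/2$ pairs $\{j,-j\}\subset(\Z/p)^*$ consists of a quadratic residue and a nonresidue.
Choose the residue from $(p+1)/4$ of these pairs, and the nonresidue from the other $(p-3)/4$.
The chosen elements form a CM type $\Phi$ with
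\begin{equation}\label{eq phi}
\sum_{j\in\Phi}\kappa(j)=1.
\end{equation}
Let $\zeta=e^{2\pi i/p}$, and embed $\Z[\zeta]$ in $\C^\Phi$ by $\zeta\mapsto(\zeta^j)_{j\in\Phi}$.
The quotient $A=\C^\Phi/\Z[\zeta]$ is an abelian variety of dimension $(p-1)/2\geq3$.
Multiplication by $\zeta$ is an automorphism $g$ of order $p$ with finitely many fixed points.
The eigenvalues of $g^*$ on $H^{1,0}(A)$ are the $\zeta^j$ with $j\in\Phi$.

\section{The Congruence for Automorphisms of Finite Order}\label{sec hodge}

Here we define the basic invariant and prove that its value on any variety is divisible by $h$.

Let $K_0^{\mathrm{aut}}$ be the Grothendieck group of pairs $(H,g)$, where $H$ is a graded-polarizable rational mixed Hodge structure and $g$ is an automorphism of $H$ of finite order.
Let $H_j\subset H\otimes\C$ be the $\zeta^j$-eigenspace of $g$.

\begin{defn}
The homomorphism $\theta\colon K_0^{\mathrm{aut}}\to\Z$ is given by
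\[
\theta(H,g)=\sum_{j\bmod p}\kappa(j)\sum_{a\in\Z}a\cdot\dim\Gr^a_FH_j .
\]
For a complex variety $Z$ with an automorphism $g$ of finite order, we put
\[
[Z,g]=\sum_i(-1)^i[H^i_c(Z;\Q),g^*],\qquad \theta(Z,g)=\theta([Z,g]).
\]
\end{defn}

\begin{lemma}\label{lem linear}
We have $\theta(H,g^{-1})=-\theta(H,g)$.
If $H'$ is a mixed Hodge structure with the trivial automorphism, then $\theta(H'\otimes H)=\dim H'\cdot\theta(H)$.
In particular, $\theta$ is invariant under Tate twists.
\end{lemma}

\begin{proof}
The first claim holds because $\kappa$ is odd.
For the second, the definition gives
\[
\theta(H'\otimes H)=\dim H'\cdot\theta(H)+\Bigl(\sum_a a\dim\Gr^a_FH'\Bigr)\sum_j\kappa(j)\dim H_j .
\]
As $g$ is defined over $\Q$, the dimension of $H_j$ is the same for all $j\not\equiv0$.
So the last sum vanishes.
\end{proof}

\begin{prop}\label{prop fixed}
Let $Z$ be smooth and projective, and let $g^p=1$.
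For a component $F$ of the fixed locus, let $\zeta^{b_1(F)},\dots,\zeta^{b_c(F)}$ be the eigenvalues of $g^*$ on its conormal bundle, where $c$ is the codimension of $F$.
Then
\[
\theta(Z,g)=-h\sum_F e(F)\sum_{i}\kappa(b_i(F)).
\]
\end{prop}

\begin{proof}
Consider the polynomial
\[
E(t)=\sum_{a,b}(-1)^{a+b}\,t^a\tr\bigl(g^*\mid H^b(Z,\Omega^a_Z)\bigr)\in\Q(\zeta)[t].
\]
Since $\sum_j\kappa(j)=0$, there is a $\Q$-linear map $\lambda\colon\Q(\zeta)\to\Q$ with $\lambda(\zeta^j)=\kappa(j)$ for all $j$.
It vanishes on $\Q$, and $\theta(Z,g)=\lambda(E'(1))$.

The holomorphic Lefschetz formula \cite[Theorem 4.6]{as}, applied to the bundles $\Omega^a_Z$, yields
\[
E(t)=\sum_F\int_F\ \prod_\alpha\frac{x_\alpha(1-te^{-x_\alpha})}{1-e^{-x_\alpha}}\ \prod_i\frac{1-t\eta_ie^{-z_i}}{1-\eta_ie^{-z_i}} .
\]
Here the $x_\alpha$ are the Chern roots of $TF$, the $z_i$ are those of the eigenbundles of the normal bundle, and $\eta_i=\zeta^{b_i(F)}\neq1$.
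At $t=1$, the tangential factors become $x_\alpha$ and the normal factors become $1$.
The terms of $E'(1)$ in which a tangential factor is differentiated therefore add up to a rational number.
If a normal factor is differentiated, it is multiplied by the top degree class $\prod_\alpha x_\alpha$, so only its constant term contributes.
Hence
\[
E'(1)\equiv-\sum_Fe(F)\sum_i\frac{\eta_i}{1-\eta_i}\pmod{\Q}.
\]
For $\eta=\zeta^b\neq1$, we have
\[
\frac{\eta}{1-\eta}=-1-\frac1p\sum_{j=1}^{p-1}j\eta^j .
\]
By Dirichlet's formula, $\lambda$ sends this number to $\kappa(b)h$.
\end{proof}

\begin{thm}\label{thm hodge congruence}
For every complex variety $Z$ with an automorphism $g$ of finite order, $\theta(Z,g)\in h\Z$.
\end{thm}

\begin{proof}
The class $[Z,g]$ is additive for decompositions into $g$-stable locally closed subsets, so we may assume that $Z$ is quasiprojective.
Only the invariants of $g^p$ in $H^*_c(Z)$ contribute to $\theta$, and they form the mixed Hodge structure $H^*_c(Z/\langle g^p\rangle)$.
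We may therefore assume that $g^p=1$.
By equivariant compactification, equivariant resolution and induction on the dimension, $[Z,g]$ is then an integral combination of classes of smooth projective varieties with automorphisms of order dividing $p$.
Proposition~\ref{prop fixed} applies to each of them.
\end{proof}

\section{Nearby Cycles}\label{sec nearby}

We now pass from automorphisms to monodromy, and obtain an obstruction for mixed Hodge modules on $\Gm$.

On a dense Zariski open subset of $\Gm$, a mixed Hodge module is, up to a shift, an admissible variation of mixed Hodge structure.
Its limit at $0$ carries the semisimple part $T_s$ of the monodromy, which is an automorphism of finite order.
Passing to the limit is exact, and it commutes with tensoring by constant mixed Hodge structures.
This gives a $K_0(\MHS)$-linear map
\[
\psi\colon K_0(\MHM(\Gm))\longrightarrow K_0^{\mathrm{aut}},
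\]
normalized to send a variation in degree zero to its limit.
The value $\psi(M)$ depends only on the restriction of $M$ to a dense open subset.
We put $\Theta=\theta\circ\psi$.

We use the following form of Steenbrink's description \cite{steenbrink} of the limit.

\begin{thm}[{See \cite[Theorem 4.2.1]{dl} and \cite[Proposition 3.17]{glm}}]\label{thm dl}
Let $f\colon\mathcal Y\to\Aff^1$ be a projective morphism from a smooth variety, such that $f^{-1}(0)$ is a divisor with simple normal crossing support $\bigcup_iE_i$.
For $I\neq\varnothing$, let $E_I^\circ$ be the set of points lying on exactly the $E_i$ with $i\in I$.
There are cyclic \'etale covers $\widetilde E_I^\circ\to E_I^\circ$, with deck transformations $g_I$, such that
\[
\psi\bigl([f_*\Q^H_{\mathcal Y}]|_{\Gm}\bigr)=\sum_{I\neq\varnothing}(1-\LL)^{|I|-1}\,[\widetilde E_I^\circ,g_I].
\]
\end{thm}

\begin{thm}\label{thm obstruction}
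We have $\Theta(\Mo(\Gm))\subset h\Z$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem linear}, it suffices to consider the classes $\Hdg[Y\to\Gm]$.
The group $K_0(\Var_{\C(t)})$ is generated by smooth projective varieties.
By resolution of singularities, each of these is the generic fiber of a morphism as in Theorem~\ref{thm dl}.
So, over a dense open subset of $\Gm$, the class of $Y$ is an integral combination of classes of such morphisms.
For each of them, Theorem~\ref{thm dl} and Lemma~\ref{lem linear} show that $\Theta$ takes the value $\sum_i\theta(\widetilde E_{\{i\}}^\circ,g_{\{i\}})$.
This is divisible by $h$ by Theorem~\ref{thm hodge congruence}.
\end{proof}

\section{Proof of Theorem \ref{thm main}}\label{sec proof main}

We construct the fourfold as a twisted family of cones over a surface, and then evaluate $\Theta$ along its singular locus.

\subsection{The Construction}
Let $(A,g)$ be as in Section~\ref{sec cm}.
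Intersect the projective variety $A/\langle g\rangle$ with $\dim A-2\geq1$ general very ample divisors.
These avoid the images of the finitely many fixed points.
The preimage $Y\subset A$ of the intersection is a smooth surface on which $g$ acts freely.
It is cut out by ample divisors with smooth successive intersections.
By the Lefschetz hyperplane theorem, $Y$ is connected and $H^1(A)\to H^1(Y)$ is an equivariant isomorphism of Hodge structures.

Choose a very ample $g$-linearized line bundle $\mathcal L$ on $Y$.
Let $CY$ be the associated normal projective cone, with vertex $o$.
The complement $CY\setminus\{o\}$ is a line bundle over $Y$, so $g$ acts freely on it.
Let $g$ act on $\PP^1$ by $s\mapsto\zeta s$, and put
\[
X=(CY\times\PP^1)/\langle g\rangle .
\]
This is a normal projective fourfold.
Its singular locus is the image $S\cong\PP^1$ of $\{o\}\times\PP^1$, with coordinate $t=s^p$.
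Let $i\colon\Gm\to X$ be the inclusion of $S\setminus\{0,\infty\}$.

\subsection{The Obstruction}
Let $P^0=\Q$, $P^1=H^1(Y)$ and $P^2$ be the primitive cohomology groups of $Y$ with respect to $c_1(\mathcal L)$.
They are Hodge structures with an action of $g$.

\begin{prop}\label{prop value}
We have $\Theta(i^*[IC_X])=\pm1$.
\end{prop}

\begin{proof}
The stalk of $IC_{CY}$ at $o$ is the cohomology of the punctured affine cone in degrees $k\leq2$, and it vanishes in higher degrees.
By the Gysin sequence and hard Lefschetz, it is $P^k$ in degree $k$, compatibly with the Hodge structure and with $g$.
The map $CY\times\Gm\to X$ is \'etale.
Hence the cohomology sheaves of $i^*IC_X$ are the variations obtained from the constant variations $P^k$ by descent along $s\mapsto s^p$.
Their limits at $0$ are the $P^k$, with monodromy $g^*$ or $(g^*)^{-1}$ according to convention.
So, with one overall sign,
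\[
\pm\Theta(i^*[IC_X])=\theta(P^0)-\theta(P^1)+\theta(P^2).
\]
Here $\theta(P^0)=0$, and $\theta(P^1)=1$ by \eqref{eq phi}.
The Lefschetz decomposition gives
\[
[Y,g]=(1+\LL+\LL^2)[P^0]-(1+\LL)[P^1]+[P^2].
\]
As $g$ has no fixed points on $Y$, Proposition~\ref{prop fixed} gives $\theta(Y,g)=0$.
By Lemma~\ref{lem linear}, it follows that $\theta(P^2)=2$.
The alternating sum is therefore $0-1+2=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
If $N[IC_X]\in\Mo(X)$, then $N\,i^*[IC_X]\in\Mo(\Gm)$.
By Theorem~\ref{thm obstruction} and Proposition~\ref{prop value}, $\pm N\in h\Z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor sharp}]
The case $n\leq3$ is Proposition~\ref{prop threefold}.
For $n\geq4$, the class $[IC_{X\times\PP^{n-4}}]$ restricts to $[IC_X]$ on $X\times\{\mathrm{pt}\}$.
So the conclusion of Theorem~\ref{thm main} holds for $X\times\PP^{n-4}$.
It remains to recall that $h(-p)\to\infty$ by Heilbronn's theorem \cite{heilbronn}.
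\end{proof}

\section{The Congruence over Finite Fields}\label{sec finite}

This section proves the analog of Theorem~\ref{thm hodge congruence} for Frobenius slopes.
Resolution of singularities is not available here, so we push forward to a curve and use the product formula for local constants.

Let $q\neq\ell$ be a prime with $q\equiv1\bmod p$.
Choose a field isomorphism $\Qlb\cong\overline\Q_q$, and let $v$ be the resulting valuation on $\Qlb$, with $v(q)=1$.
From now on, $\zeta$ denotes a primitive $p$-th root of unity in $\Qlb$, and cohomology has coefficients in $\Qlb$.

Let $Z$ be a quasiprojective variety over $\F_q$ with an automorphism $g$ such that $g^p=1$.
Let $H^i_c(Z)_j$ be the $\zeta^j$-eigenspace of $g^*$ on $H^i_c(Z_{\overline\F_q})$, and let $\Fr$ be the geometric Frobenius.
We put
\[
\theta_q(Z,g)=\sum_{j\bmod p}\kappa(j)\sum_i(-1)^i\,v\bigl(\det(\Fr\mid H^i_c(Z)_j)\bigr).
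\]

\subsection{Local Constants}
Let $x\in\{0,\infty\}\subset\PP^1_{\F_q}$, and let $V$ be a representation of the Galois group of the local field at $x$.
We write $\epsilon_0(V)$ for the local constant of the extension by zero of $V$, formed with $dt/t$ and a fixed nontrivial additive character of $\F_q$; see \cite[Section 3.1]{laumon}.
It is multiplicative in exact sequences.
On a semisimple representation, inertia acts through a finite quotient, by the monodromy theorem.
We need two facts about semisimple $V$.

\begin{enumerate}
\item[(E1)] Suppose that wild inertia fixes no nonzero vector of $V$, and let $\eta$ be a tame character of finite order.
Then $\epsilon_0(V\otimes\eta)/\epsilon_0(V)$ is a value of $\eta$, hence a root of unity \cite[Th\'eor\`eme 4.6]{dh}.
\item[(E2)] There are a constant $c$ and an identification of the group of finite order characters of tame inertia with $\Z_{(q)}/\Z$ with the following property.
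If $V$ is tame and its inertia characters are $y_1,\dots,y_d\in\Z_{(q)}/\Z$, then
\[
v(\epsilon_0(V))=cd+\{y_1\}+\dots+\{y_d\}.
\]
\end{enumerate}

Fact (E2) is Stickelberger's theorem.
Indeed, an irreducible tame representation of dimension $d$ is induced from a character of the unramified extension of degree $d$.
Since $dt/t$ has a simple pole, its constant is a Gauss sum over $\F_{q^d}$, up to a root of unity and a normalizing factor $q^{cd}$ \cite[Section 5.10]{deligne}.
The valuation of that Gauss sum is the sum of the fractional parts over the Frobenius orbit of the character.

\begin{lemma}\label{lem local}
Let $V$ be a virtual representation whose character takes rational values on inertia.
Let $\eta$ be a ramified character of order $p$.
Then
\[
\sum_{j\bmod p}\kappa(j)\,v\bigl(\epsilon_0(V\otimes\eta^j)\bigr)\in h\Z .
\]
\end{lemma}

\begin{proof}
Terms that are independent of $j$ contribute nothing, because $\sum_j\kappa(j)=0$.
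By (E1), we may therefore replace $V$ by its invariants under wild inertia.
The character remains rational on inertia, since it is obtained by averaging over a finite group.
Consequently, the multiplicity of $y\in\Z_{(q)}/\Z$ in $V$ depends only on the order of $y$.
By M\"obius inversion, the restriction of $V$ to inertia is an integral combination of the sums $\sum_{my=0}[y]$, with $m$ prime to $q$.

Let $\eta$ correspond to $b/p$ under (E2).
The distribution relation gives
\[
\sum_{my=0}\Bigl\{y+\frac{bj}p\Bigr\}=\Bigl\{\frac{mbj}p\Bigr\}+\frac{m-1}2 .
\]
By (E2) and \eqref{eq dirichlet}, the sum belonging to $m$ thus contributes $-\kappa(mb)h$.
\end{proof}

\subsection{The Global Congruence}

\begin{thm}\label{thm finite}
For all $(Z,g)$ as above, $\theta_q(Z,g)\in h\Z$.
\end{thm}

\begin{proof}
The invariant $\theta_q$ is additive for $g$-stable decompositions, and it vanishes on the fixed locus.
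So we may assume that $Z\to U=Z/\langle g\rangle$ is a torsor under $\langle g\rangle\cong\mu_p(\F_q)$.
After stratifying $U$, this torsor is given by $z^p=f$ for a morphism $f\colon U\to\Gm$.
Put $\mathcal F=Rf_!\Qlb$.
By the projection formula, there is a rank one Kummer sheaf $\mathcal K$ of order $p$ on $\Gm$ such that
\[
H^*_c(Z)_j=H^*_c(\mathbb G_{m,\overline\F_q},\mathcal F\otimes\mathcal K^{j}).
\]
Laumon's product formula \cite[Th\'eor\`eme 3.2.1.1]{laumon}, applied to the extension by zero to $\PP^1$ and the form $dt/t$, states that
\[
\prod_i\det\bigl(-\Fr\mid H^i_c(Z)_j\bigr)^{(-1)^{i+1}}
=q^{\operatorname{rk}\mathcal F}\prod_{x\in|\PP^1|}\epsilon_x(\mathcal F\otimes\mathcal K^{j}),
\]
where $\operatorname{rk}$ is the generic virtual rank.
At $x\in\Gm$, the sheaf $\mathcal K$ is unramified and of finite order.
Twisting by it changes $\epsilon_x$ only by a root of unity \cite[Section 3.1.5]{laumon}.
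Hence
\[
\theta_q(Z,g)=-\sum_{x\in\{0,\infty\}}\ \sum_j\kappa(j)\,v\bigl(\epsilon_0(V_x\otimes\eta_x^j)\bigr),
\]
where $V_x$ and $\eta_x$ are the local representations of $\mathcal F$ and $\mathcal K$.
The character $\eta_x$ is ramified of order $p$.
The virtual representation $V_x$ is the alternating sum of the compactly supported cohomology groups of the generic fiber of $f$.
Such a sum has integer traces on inertia; see \cite{ochiai}, or apply \cite[Th\'eor\`eme 9.8]{deligne} to the integer-valued trace function of $\mathcal F$.
Lemma~\ref{lem local} finishes the proof.
\end{proof}

\section{Reduction Modulo $q$}\label{sec reduction}

We next transfer the congruence to arbitrary varieties over $F=\Q_q$, with no assumption on their reduction.

The field $F$ contains $\mu_p$, so $F(q^{1/p})/F$ is a totally ramified cyclic extension of degree $p$.
Let $\tau\colon G_F\to\langle\zeta\rangle$ be a character with kernel $G_{F(q^{1/p})}$.
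Choose a geometric Frobenius element $\varphi\in\ker\tau$.
For a $\Qlb$-representation $V$ of $G_F$, let $V_j$ be the direct sum of those composition factors on which inertia acts through $\tau^j$.
The formula
\[
\theta_F(V)=\sum_{j\bmod p}\kappa(j)\,v\bigl(\det(\varphi\mid V_j)\bigr)
\]
defines an additive function on $R_\ell(F)$.

\begin{lemma}\label{lem semilinear}
Let $M/F$ be a finite Galois extension containing $q^{1/p}$, with group $\Gamma$ and residue field $k_M$.
Let $Z$ be a quasiprojective $k_M$-variety with an action of $\Gamma$ covering the action on $k_M$.
Then the virtual $G_F$-representation $H^*_c(Z\otimes_{k_M}\overline\F_q)$ has $\theta_F\in h\Z$.
\end{lemma}

\begin{proof}
Let $\Gamma'=\Gal(M/F(q^{1/p}))$, and let $I'$ be its inertia subgroup.
The group $\Gamma'$ surjects onto $\Gal(k_M/\F_q)$.
The quotient $Z_0=Z/\Gamma'$ is a variety over $\F_q$, on which $\Gamma/\Gamma'\cong\Z/p$ acts.
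We have
\[
H^*_c(Z_0\otimes_{\F_q}\overline\F_q)=H^*_c(Z\otimes_{\F_q}\overline\F_q)^{\Gamma'}=H^*_c(Z\otimes_{k_M}\overline\F_q)^{I'} .
\]
Under this identification, $\Fr$ corresponds to $\varphi$, and inertia acts through $\Gamma/\Gamma'$.
Only the $I'$-invariants contribute to $\theta_F$.
So $\theta_F$ equals $\theta_q(Z_0,g)$ for a suitable generator $g$ of $\Gamma/\Gamma'$, and Theorem~\ref{thm finite} applies.
\end{proof}

We need the equivariant form of de Jong's alteration theorem \cite{dejong}, as refined by Gabber.

\begin{thm}[{See \cite[Proposition 4.4.1]{vidal} and \cite[Section 4]{zheng}}]\label{thm alteration}
Let $Y$ be an integral variety over $F$.
There are a finite extension $L/F$, an integral projective strictly semistable scheme $\mathcal Y$ over $\mathcal O_L$, and a finite group $G$ acting compatibly on $\mathcal Y$ and $\mathcal O_L$ over $\mathcal O_F$, such that $\mathcal Y_L/G$ is birational to $Y$ over $F$.
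\end{thm}

If $Y$ is not geometrically irreducible, the cited result is applied over the algebraic closure of $F$ in $F(Y)$.

\begin{thm}\label{thm padic}
For every variety $Y$ over $F$, we have $\theta_F([Y]_\ell)\in h\Z$.
\end{thm}

\begin{proof}
By additivity and induction on the dimension, it suffices to treat one integral variety in each birational class.
We may thus take $Y=\mathcal Y_L/G$ as in Theorem~\ref{thm alteration}.
Choose a finite Galois extension $M/F$ containing $L$ and $q^{1/p}$, with group $\Gamma$.
The group $G\times\Gamma$ acts on
\[
\mathcal Y'=\coprod_{\iota\colon L\to M}\mathcal Y\otimes_{\mathcal O_L,\iota}\mathcal O_M ,
\]
where $\iota$ runs through the $F$-embeddings.
The action of $G$ is $\mathcal O_M$-linear.
The geometric generic fiber of $\mathcal Y'$ over $\mathcal O_M$ is $\mathcal Y_L\otimes_F\overline F$.
Let $Z$ be the special fiber, and put $\overline Z=Z\otimes_{k_M}\overline\F_q$.
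Proper base change gives
\begin{equation}\label{eq nearby}
[Y]_\ell=\sum_{a,b}(-1)^{a+b}\bigl[H^a(\overline Z,R^b\Psi\Qlb)^G\bigr].
\end{equation}

Nearby cycles do not change under extension of the base trait, so the formula for semistable schemes applies; see \cite[Section 1.1]{tsaito2}.
If $\nu$ is the normalization map of $Z$ and $\mathcal N=\nu_*\Qlb$, it reads
\[
R^b\Psi\Qlb\cong\Lambda^b(\mathcal N/\Qlb)(-b).
\]
This isomorphism is given by the Kummer classes of the branches and by cup products.
It is canonical, and therefore equivariant for $G\times G_F$.

Let $Z_m\subset Z$ be the locus where exactly $m$ branches meet.
Over $Z_m$, the map $\nu$ is finite \'etale.
In the Grothendieck group of equivariant sheaves on $Z_m$, we have
\[
[\Lambda^b(\mathcal N/\Qlb)]=\sum_{c=0}^b(-1)^{b-c}[\Lambda^c\mathcal N].
\]
For $c\leq1$, the sheaf $\Lambda^c\mathcal N$ is the direct image of the constant sheaf under a finite \'etale cover.
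For $c\geq2$, let $\rho$ be the cover of $Z_m$ that parametrizes sets of $c$ branches.
Let $\widetilde\rho$ be the cover that parametrizes such sets together with an ordering up to even permutations.
Then $\widetilde\rho_*\Qlb\cong\rho_*\Qlb\oplus\Lambda^c\mathcal N$.
All these covers carry actions of $G\times\Gamma$.

On compactly supported cohomology, the twist $(-b)$ is effected by the product with $\Aff^b$, and taking $G$-invariants is effected by the quotient by $G$.
Hence \eqref{eq nearby} is an integral combination of classes to which Lemma~\ref{lem semilinear} applies.
\end{proof}

\section{Proof of Theorem \ref{thm arithmetic}}\label{sec proof arithmetic}

We twist the abelian variety of Section~\ref{sec cm} at a single place, so that inertia at that place acts through $g$.

\begin{proof}[Proof of Theorem \ref{thm arithmetic}]
The pair $(A,g)$ is defined over a finite Galois extension $k/\Q$ containing $\mu_p$.
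By Cassels' embedding theorem \cite{cassels}, a compositum $Kk$ embeds in $\Q_q$ for infinitely many primes $q$.
Fix such a prime $q\neq\ell$, above which $A$ has good reduction, and fix an embedding $Kk\subset F=\Q_q$.
Then $q$ splits completely in $k$, and $q\equiv1\bmod p$.

Choose $u\in k^*$ of valuation $1$ at one place $w_0$ above $q$, and of valuation $0$ at all other places above $q$.
Let $A_u$ be the twist of $A$ by the Kummer character $G_k\to\mu_p\cong\langle g\rangle$ of $u$.
Let $B$ be the Weil restriction of $A_u$ from $k$ to $\Q$.
Then
\[
B_F=\prod_{w\mid q}A_u\otimes_kk_w .
\]
Put $V=H^1(B_{\overline F})$.
The factors with $w\neq w_0$ have unramified cohomology, so they do not contribute to $V_j$ for $j\not\equiv0$.

Consider the factor at $w_0$.
The group $H^1(A_{\overline F})$ is the sum of the lines $H_b$, $b\in(\Z/p)^*$, on which $g^*=\zeta^b$.
Let $\alpha_b$ be the eigenvalue of Frobenius on $H_b$.
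The Frobenius endomorphism of the reduction of $A$ lies in the CM field $\Q(g)$, and $q$ splits completely in this field.
The Shimura-Taniyama formula \cite[Lemme 5]{tate} says that, at a place of $\Q(g)$ above $q$, the normalized valuation of Frobenius is the proportion of embeddings inducing that place which belong to the CM type.
Here each place is induced by exactly one embedding.
So there is $c\in(\Z/p)^*$, accounting for the identifications of roots of unity, such that
\[
v(\alpha_b)=1\ \text{ for } b\in c\Phi,\qquad v(\alpha_b)=0\ \text{ otherwise}.
\]
After twisting by $u$, inertia acts on $H_b$ through $\tau^{ab}$ for a fixed $a\in(\Z/p)^*$, and $\varphi$ acts by $\alpha_b$ times a root of unity.
By \eqref{eq phi},
\[
\theta_F(V)=\sum_{b\in c\Phi}\kappa(ab)=\kappa(ac)=\pm1 .
\]
Since $\dim V_j=1$ for all $j\not\equiv0$, every Tate twist of $V$ has the same value of $\theta_F$.

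Now suppose that $N[H^1(B_{\overline K},\Q_\ell)]\in\Mo_\ell(K)$.
Then there are $n\geq0$ and $K$-varieties $Y_1,Y_2$ with
\[
N\,\LL^n[H^1(B_{\overline K},\Q_\ell)]=[Y_1]_\ell-[Y_2]_\ell .
\]
Restrict this equation to $G_F$ and apply $\theta_F$.
Theorem~\ref{thm padic} gives $\pm N\in h\Z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor arithmetic}]
Take $p=23$, and let $B$ be given by Theorem~\ref{thm arithmetic}.

(a) The $\ell$-adic realization defines a ring homomorphism $K_0(\Mot_K)\to R_\ell(K)$.
It sends the class of any variety $Y$ to $[Y]_\ell$, since it does so for the smooth projective varieties, which generate $K_0(\Var_K)$.
The Chow motive $h^1(B_K)$ of \cite{dm} is sent to $-[H^1(B_{\overline K},\Q_\ell)]\notin\Mo_\ell(K)$.

(b) Let $Y\subset B_K$ be a general complete intersection surface, and let $CY$ be a normal projective cone over it, with vertex $o$.
The stalk computation and the Lefschetz decomposition in the proof of Proposition~\ref{prop value} also hold in $\ell$-adic cohomology.
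They give
\[
\sum_i(-1)^i[IH^i(CY_{\overline K})]=[CY\setminus\{o\}]_\ell+[Y]_\ell-\LL-\LL^2+\LL\,[H^1(B_{\overline K})].
\]
All terms on the right but the last lie in $\Mo_\ell(K)$, and $\LL$ is a unit of that ring.

(c) Let $K=\Q$, and suppose that $L(B,s)$ has such a product expression.
Compare the coefficients at almost all primes, using the Grothendieck trace formula.
This shows that $[H^1(B_{\overline\Q},\Q_\ell)]$ has the same Frobenius traces as an element of $\Mo_\ell(\Q)$.
By the Chebotarev density theorem and the linear independence of characters, the two classes are equal.
This contradicts Theorem~\ref{thm arithmetic}.
\end{proof}

\section{An Example: The Prime $23$}

The quadratic residues modulo $23$ are
\[
1,\,2,\,3,\,4,\,6,\,8,\,9,\,12,\,13,\,16,\,18 .
\]
Their sum is $92$ and that of the nonresidues is $161$, so $h=(161-92)/23=3$.

Consider first the hyperelliptic curve $C\colon y^2=x^{23}+1$, with $g(x,y)=(\zeta x,y)$.
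The form $x^{j-1}dx/y$ has eigenvalue $\zeta^j$, so the Jacobian of $C$ has CM type $\{1,\dots,11\}$.
This set contains seven residues and four nonresidues.
Hence $\theta(H^1(C))=3$ and $\theta(C,g)=-3$.
On the other hand, $g$ has two fixed points with local coordinate $x$, and one with local coordinate $x^{11}/y$.
Proposition~\ref{prop fixed} gives the same value,
\[
\theta(C,g)=-3\bigl(\kappa(1)+\kappa(1)+\kappa(11)\bigr)=-3 .
\]

Now change one element of the CM type, and take
\[
\Phi=\{2,3,\dots,11,22\}.
\]
Then $\sum_{j\in\Phi}\kappa(j)=1$, so the corresponding abelian variety $A$ of dimension $11$ has $\theta(H^1(A))=1$.
The automorphism $g$ has $23$ fixed points on $A$, and Proposition~\ref{prop fixed} gives $\theta(A,g)=-69$.
Thus the full cohomology of $A$ satisfies the congruence modulo $3$, while $H^1(A)$ violates it.

For the surface $Y\subset A$, we have $\theta(P^1)=1$ and $\theta(P^2)=2$.
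The cohomology of $Y$ contains $P^1$ twice, in degrees $1$ and $3$, and has invariant $-2+2=0$.
The stalk of the intersection complex of the cone contains $P^1$ only once, and has invariant $-1+2=1$.
So neither $[IC_X]$ nor $2[IC_X]$ is motivic on the fourfold $X=(CY\times\PP^1)/\langle g\rangle$.

\end{document}
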